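\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dy}{\frac{dy}{|y|^{d+\alpha}}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bw}{\bar w}

\begin{document}

\title{On the Cauchy problem and the martingale problem for integro-differential operators beyond the square-Dini condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study parabolic equations of order $\alpha\in(0,2)$ with kernel $m(t,x,y)/|y|^{d+\alpha}$, where $m$ is bounded, nondegenerate, measurable in $(t,y)$, and has modulus of continuity $w$ in $x$. If $w(r)|\log r|^{1/2}$ is small near zero, the Cauchy problem is uniquely solvable in Sobolev classes, for $1<p<\infty$ and data with a logarithmic amount of smoothness. If $w(r)$ is a large multiple of $|\log r|^{-1/2}$, both Sobolev solvability and uniqueness can fail. For $m$ bounded away from zero we find the exact criterion for uniqueness. The martingale problem is well posed for all kernels with modulus $O(w)$ if and only if
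\[
\liminf_{r\to0}\frac{1}{\log\log(1/r)}\int_r^1\frac{w(s)^2}{s}\,ds=0 .
\]
The same criterion decides the uniqueness of viscosity solutions.

MSC classes: 45K05, 60J75, 35B65
\end{abstract}

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{cp}
\partial_tu=Au-\lambda u+f\quad\text{in }E=[0,T]\times\R^d,\qquad u(0,\cdot)=0,
\end{equation}
where $\lambda\ge0$, $\alpha\in(0,2)$, $\chi_\alpha(y)=1_{\alpha>1}+1_{\alpha=1}1_{|y|\le1}$ and
\[
Av(t,x)=\int\big[v(x+y)-v(x)-\chi_\alpha(y)(\nabla v(x),y)\big]\,m(t,x,y)\dy .
\]
The density $m$ is bounded, nondegenerate and only measurable in $(t,y)$. We ask what has to be assumed about its modulus of continuity $w$ in $x$.

Elliptic equations with $m$ independent of $x$ were solved in $L_p$ in \cite{DK}. Mikulevicius and Pragarauskas \cite{MP} proved that \eqref{cp} has a unique solution in $H^\alpha_p$ for each $f\in L_p$, provided $w(r)=o(r^\beta)$ with a corresponding integrability condition, $p>d/\beta$ and $p\ge2$. They applied this to the martingale problem. The restriction on $p$ was removed in \cite{DJK1}, and elliptic equations with a Dini modulus were treated in \cite{Ryu}. The best result so far is due to Dong, Jung and Kim \cite{DJK2}: the $L_p$-theory holds, also with weights, under the square-Dini condition
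\begin{equation}\label{sd}
\int_0^1w(r)^2\,\frac{dr}{r}<\infty .
\end{equation}
Adapting a construction of C.~Liu, they also show that the $L_p$-estimates can fail whenever \eqref{sd} fails. For the martingale problem, uniqueness is known under Dini-type conditions \cite{BT,Jin}. For second order operators continuity of the coefficients is enough \cite{SV}, and the nonuniqueness example of \cite{Nad} has discontinuous coefficients.

The failure of an estimate leaves open whether \eqref{cp} has solutions, and whether they are unique, when \eqref{sd} is violated. We prove the following.
\begin{itemize}
\item Sobolev solvability survives up to $w(r)=c|\log r|^{-1/2}$ with $c$ small. The data must satisfy $|f(\cdot+h)-f|_p\le C\exp(-\kappa\int_{|h|}^1w^2\,dr/r)$. This is no restriction under \eqref{sd}, and it is necessary up to the value of $\kappa$.
\item Uniqueness for the martingale problem and for viscosity solutions holds in a still larger range, which we determine exactly.
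\item Outside this range uniqueness fails for a continuous kernel that is radial in $y$ and as close to $1$ as we please. Thus the Stroock--Varadhan theorem does not extend to these operators. To our knowledge no such example was known.
\end{itemize}

Several ideas come from other work. The splitting of $A$ into a paraproduct and a remainder, and Lemma \ref{para}, are those of \cite{DJK2}. The localization follows \cite{Kry,MP}. The results on uniqueness were suggested by the theory of $g$-measures. There, square summable variations \cite{JO} and variations $o(n^{-1/2})$ \cite{JOP} give uniqueness, while the block constructions of \cite{BK,BHS} destroy it. Mollifying a forward equation and estimating the ratio of two solutions are familiar devices for diffusions \cite{Fig,BKRS}. The duality used for viscosity solutions goes back to \cite{FV}. Concentration of periodic adjoint solutions, together with an oscillation bound on the torus, was used in \cite{JX} to disprove the nonlocal Aleksandrov--Bakelman--Pucci estimate.

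Section 2 contains the statements. Section 3 collects the estimates of the operator, and Section 4 gives the proof of the main theorem. Uniqueness is the topic of Section 5. The counterexamples are in Section 6.

\section{Notation and main results}

We write $|\cdot|_p$ for the norm of $L_p(E)$, and $|u|_{\beta,p}=|(1-\Delta)^{\beta/2}u|_p$. The space $\HH^\alpha_p(E)$ consists of all $u$ with $|u|_{\alpha,p}<\infty$ such that $u(t)=\int_0^t\partial_tu\,ds$ with $\partial_tu\in L_p(E)$. Put
\[
u^h(t,x)=u(t,x+h),\qquad \delta_hu=u^h-u,\qquad \nabla^\alpha_yu=\delta_yu-\chi_\alpha(y)(\nabla u,y).
\]
A \emph{kernel} is a bounded real Borel function $a(t,x,y)$ which, if $\alpha=1$, satisfies
\begin{equation}\label{canc}
\int_{r<|y|<R}y\,a(t,x,y)\frac{dy}{|y|^{d+1}}=0,\qquad 0<r<R .
\end{equation}
We set
\[
A^a_{t,z}v(x)=\int\nabla^\alpha_yv(x)\,a(t,z,y)\dy,\qquad A^av(t,x)=A^a_{t,x}v(x),
\]
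and $A=A^m$, $\partial^\alpha=A^1$.

A \emph{modulus} is a bounded, concave, nondecreasing function $w$ on $[0,\infty)$ with $w(0)=w(0+)=0$ and $w>0$ elsewhere. In particular $w(Lr)\le(1+L)w(r)$. A kernel \emph{has modulus} $w$ if $|a(t,x,y)-a(t,x',y)|\le w(|x-x'|)$. Concavity costs nothing, because the exact modulus of continuity has a concave majorant that is at most twice as large. Let
\[
w_n=w(2^{-n}),\qquad W_n=\sum_{j=1}^nw_j^2=\frac1{\log2}\int_{2^{-n}}^1w(r)^2\frac{dr}r+O(1).
\]

\noindent\textbf{Assumption A.} The kernel $m$ has modulus $w$, and $m_0(t,y)\le m(t,x,y)\le K$. Here $m_0\ge0$ is measurable, homogeneous of degree zero in $y$, and
\[
\int_{S^{d-1}}|(\theta,\xi)|^\alpha m_0(t,\theta)\,d\theta\ge\eta>0,\qquad t\in[0,T],\ |\xi|=1 .
\]

For $\kappa\ge0$ let $L^\kappa_p(E)$ be the space of $f$ with finite norm
\[
\|f\|_{p,\kappa}=|f|_p+\sup_{n\ge1}e^{\kappa W_n}\omega_n(f),\qquad \omega_n(f)=\sup_{|h|\le2^{-n}}|\delta_hf|_p .
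\]
Let $\HH^{\alpha,\kappa}_p(E)$ be the Banach space of $u\in\HH^\alpha_p(E)$ with $u,\partial_tu,\partial^\alpha u\in L^\kappa_p(E)$.

Fix $\phi$ in the Schwartz class $\mathcal S$ with $\hat\phi(\xi)=1$ for $|\xi|\le1$ and $\hat\phi(\xi)=0$ for $|\xi|\ge2$. Let $S_n$ be convolution in $x$ with $2^{nd}\phi(2^n\cdot)$. Without \eqref{sd}, $A$ need not be defined on all of $\HH^\alpha_p(E)$. For $u$ in this space we therefore say that $Au=g$ if $\int_0^tAS_nu\,ds\to\int_0^tg\,ds$ in $\mathcal S'(\R^d)$ for every $t$. Our main theorem is the following.

\begin{theorem}\label{main}
Let $1<p<\infty$ and let Assumption A hold. There is $\kappa_0=\kappa_0(d,\alpha,p,K,\eta)$ with the following property. Suppose that
\begin{equation}\label{hyp}
\kappa\ge\kappa_0,\qquad \kappa\,\limsup_{n\to\infty}nw_n^2<\tfrac14 .
\end{equation}
Then $AS_nu$ converges in $L_p(E)$ for every $u\in\HH^{\alpha,\kappa}_p(E)$, and $A:\HH^{\alpha,\kappa}_p(E)\to L^\kappa_p(E)$ is bounded. For every $\lambda\ge0$ and $f\in L^\kappa_p(E)$, problem \eqref{cp} has a unique solution $u\in\HH^{\alpha,\kappa}_p(E)$, and
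\[
\|\partial_tu\|_{p,\kappa}+\|\partial^\alpha u\|_{p,\kappa}+(1+\lambda)\|u\|_{p,\kappa}\le N\|f\|_{p,\kappa}
\]
with $N=N(d,\alpha,p,K,\eta,w,\kappa,T)$.
\end{theorem}

Under \eqref{sd} we have $nw_n^2\to0$ and $L_p^\kappa=L_p$. In that case Theorem \ref{main} is the unweighted theorem of \cite{DJK2}, and it contains the main theorem of \cite{MP}. The new case is $W_n\to\infty$. For example, if $w(r)=o(|\log r|^{-1/2})$, the theorem applies for all $p$ and all $f\in L_p$ such that $|\delta_hf|_p=O(|\log|h||^{-b})$ for some $b>0$.

In the remaining statements $\lambda=0$. A law $\mathbf P$ on $D([0,T],\R^d)$ solves the $(s,x,A)$-\emph{martingale problem} if the canonical process $X$ equals $x$ up to time $s$, and $v(X_t)-\int_s^tAv(r,X_r)\,dr$ is a martingale for each $v\in C_0^\infty(\R^d)$.

Let $\mathcal T$ be the set of $\varphi$ on $E$ with $\varphi,\partial_t\varphi,\nabla\varphi,D^2\varphi$ bounded and continuous. A function $u\in C_b(E)$ with $u(0,\cdot)=0$ is a \emph{viscosity solution} of \eqref{cp} if, for each $\varphi\in\mathcal T$, we have $\partial_t\varphi-A\varphi\le f$ at every global maximum point of $u-\varphi$ with $t>0$, and the reverse inequality at every such minimum point.

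\begin{theorem}\label{uniq}
Let $m\ge\eta>0$ be a kernel with modulus $w$. There is $\ell_0=\ell_0(d,\alpha,\eta)>0$ such that, if
\begin{equation}\label{linf}
\liminf_{n\to\infty}\frac{W_n}{\log n}\le\ell_0,
\end{equation}
then:

\emph{(a)} the $(s,x,A)$-martingale problem has exactly one solution for each $(s,x)\in E$;

\emph{(b)} if $m$ is also continuous in $t$, problem \eqref{cp} has exactly one viscosity solution for each $f\in C_b(E)$.
\end{theorem}

\begin{theorem}\label{sharp}
There are $\kappa_1,\ell_1>0$, depending only on $d$ and $\alpha$, with the following property. Let $w$ be a modulus and $0<\varepsilon\le1/2$. In each case below there is a kernel $m$ with modulus $w$ and $|m-1|\le\varepsilon$, depending only on $x_1$ and $|y|$, for which the conclusion holds.

\emph{(a)} Let $W_n\to\infty$. For $1<p<\infty$ and $0\le\kappa\le\kappa_1/p$, there is no $N$ such that $|u|_{\alpha,p}\le N\|\partial_tu-Au\|_{p,\kappa}$ for all $u\in\HH^\alpha_p(E)$ with bounded spectrum in $x$.

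\emph{(b)} Let $\limsup W_n/\log n>\ell_1$. For some $f\in\mathcal S(\R^d)$, problem \eqref{cp} has no solution in any of the spaces $\HH^\alpha_p(E)$, $1<p<\infty$.

\emph{(c)} Let $\liminf W_n/\log n>\ell_1$. For each $(s,x)$ with $s<T$, the $(s,x,A)$-martingale problem has two solutions whose marginals differ at every time $t>s$. For some smooth periodic $f$, problem \eqref{cp} has two different viscosity solutions.
\end{theorem}

The case $\kappa=0$ of part (a) is essentially known from \cite{DJK2}. Applying Theorems \ref{uniq} and \ref{sharp}(c) to constant multiples of $w$ gives the exact criterion.

\begin{corollary}
For a modulus $w$ the following are equivalent:

\emph{(i)} $\liminf_{n\to\infty}W_n/\log n=0$;

\emph{(ii)} the martingale problem is well posed for every kernel with $\inf m>0$ and modulus $Cw$, where $C>0$ is arbitrary;

\emph{(iii)} for every such kernel independent of $t$, and every $f\in C_b(E)$, problem \eqref{cp} has a unique viscosity solution.
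\end{corollary}

\begin{remark}
For $w(r)=L|\log r|^{-1/2}$ near zero, Theorems \ref{main} and \ref{uniq} apply when $L$ is small, and their conclusions fail when $L$ is large. We do not find the critical $L$. For irregular moduli, with $W_n/\log n$ small but $nw_n^2$ sometimes large, we obtain uniqueness but do not decide Sobolev solvability. Theorem \ref{uniq}, unlike Theorem \ref{main}, does not allow $m$ to vanish. Lower order terms are not considered.
\end{remark}

\section{Auxiliary results}

In Sections 3 and 4, constants $C$ depend only on $d,\alpha,p,K,\eta$. Constants $C'$ may also depend on $w$ and $\kappa$.

\subsection{Continuity of the principal part}

Let $\Delta_0=S_0$ and $\Delta_k=S_k-S_{k-1}$ for $k\ge1$. With $\mathcal M$ the Hardy--Littlewood maximal operator in $x$, put
\[
V_k=\mathcal M(2^{k\alpha}\Delta_ku),\qquad G_n=\Big|\Big(\sum_{k\ge n}V_k^2\Big)^{1/2}\Big|_p .
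\]
For $k\ge n\ge1$ we have $\Delta_k=\Delta_k(1-S_{n-2})$. The Fefferman--Stein and Littlewood--Paley inequalities \cite{St} therefore give
\begin{equation}\label{G}
G_0\le C|u|_{\alpha,p},\qquad G_n\le C|(1-S_{n-2})\partial^\alpha u|_p\le C\omega_n(\partial^\alpha u),\quad n\ge1 .
\end{equation}
The last step uses $|\delta_hg|_p\le(1+2^n|h|)\omega_n(g)$. We also need the dual Littlewood--Paley inequality. If $g_k$ has spectrum in $\{2^{k-3}\le|\xi|\le2^{k+3}\}$, then
\begin{equation}\label{LP}
\Big|\sum_kg_k\Big|_p\le C\Big|\Big(\sum_kg_k^2\Big)^{1/2}\Big|_p .
\end{equation}
For a kernel $a$, let $a_k=S_{k-3}a$ and $P^au=\sum_{k\ge0}A^{a_k}\Delta_ku$. If $a$ does not depend on $x$, then $P^a=A^a$.

\begin{lemma}[cf.\ \cite{DJK2}]\label{para}
For every kernel $a$,
\[
|A^a\Delta_ku(t,x)|\le C\sup_y|a(t,x,y)|\,V_k(t,x),\qquad |P^au|_p\le C\sup|a|\,|u|_{\alpha,p},
\]
and the series for $P^au$ converges in $L_p(E)$.
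\end{lemma}

\begin{proof}
For $\zeta\in\mathcal S$, Taylor's formula on $|y|\le1$ and a direct bound on $|y|>1$ give
\begin{equation}\label{dec}
\int|\nabla^\alpha_y\zeta(x)|\dy\le C_\zeta(1+|x|)^{-d-\alpha}.
\end{equation}
Write $\Delta_ku=S_{k+1}\Delta_ku$, let $A^a_{t,x}$ act on the convolution kernel of $S_{k+1}$, and rescale. For $\alpha=1$ the rescaling is allowed by \eqref{canc}. Then \eqref{dec} gives the first bound. For $k\ge1$ the spectrum of $A^{a_k}\Delta_ku$ lies in $\{2^{k-2}\le|\xi|\le2^{k+2}\}$. The rest follows from \eqref{LP} and \eqref{G}.
\end{proof}

Write $P=P^m$, $a^k=m-m_k$ and $Ru=\sum_{k\ge0}A^{a^k}\Delta_ku$, so that formally $A=P+R$. Since $m$ has modulus $w$, we have $|a^k|\le Cw_k$.

Assume \eqref{hyp}, and fix $n_0\ge1$ with $\kappa nw_n^2\le1/4$ for $n>n_0$. Let $\Lambda_n=1$ for $n\le n_0$ and $\Lambda_n=e^{\kappa(W_n-W_{n_0})}$ for $n>n_0$. Then
\begin{equation}\label{slow}
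\Lambda_n/\Lambda_k\le(n/k)^{1/4}\quad(1\le k\le n),\qquad \Lambda_nw_n\le\kappa^{-1/2}\quad(n>n_0).
\end{equation}
We work with the norm
\[
\|f\|=|f|_p+\sup_{n>n_0}\Lambda_n\omega_n(f),
\]
which is equivalent to $\|f\|_{p,\kappa}$. Put $\|u\|_\alpha=\|u\|+\|\partial^\alpha u\|$. The point of the next lemma is that $R$ is small in these norms, apart from a term of lower order.

\begin{lemma}\label{rem}
If $\|u\|_\alpha<\infty$, the series for $Ru$ converges in $L_p(E)$, and
\[
\|Ru\|\le C\kappa^{-1/2}\|u\|_\alpha+C'|u|_p .
\]
\end{lemma}

\begin{proof}
Let $U=\|u\|_\alpha$. By \eqref{G}, $G_n\le CU/\Lambda_n$ for all $n\ge1$. Fix $n>n_0$.

Split the indices $k\ge n$ into the sets $J_l=\{k\ge n: l\le\kappa(W_k-W_n)<l+1\}$, $l\ge0$. Since $\kappa w_k^2\le1/4$, we have $\sum_{J_l}w_k^2\le2/\kappa$. Also $\Lambda_k\ge e^l\Lambda_n$ on $J_l$. The Cauchy--Schwarz inequality on each nonempty $J_l$ gives
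\begin{equation}\label{tail}
\Big|\sum_{k\ge n}w_kV_k\Big|_p\le\sum_l(2/\kappa)^{1/2}G_{\min J_l}\le C\kappa^{-1/2}U/\Lambda_n .
\end{equation}
For the indices below $n$ we use the blocks $2^i\le k<2^{i+1}$ and \eqref{slow}:
\begin{equation}\label{head}
w_n\Big|\sum_{1\le k\le n}V_k\Big|_p\le w_n\sum_{2^i\le n}2^{i/2}G_{2^i}\le\frac{Cw_nU}{\Lambda_n}\sum_{2^i\le n}2^{i/2}\Big(\frac n{2^i}\Big)^{1/4}\le C\kappa^{-1/2}U/\Lambda_n .
\end{equation}

By Lemma \ref{para}, $|A^{a^k}\Delta_ku|\le Cw_kV_k$. Also $|V_k|_p\le C'|u|_p$ for $k\le n_0$. So \eqref{tail} with $n=n_0+1$ proves the convergence and the bound for $|Ru|_p$.

Now let $|h|\le2^{-n}$. The terms with $k\ge n$ contribute at most $C\kappa^{-1/2}U/\Lambda_n$ to $|\delta_hRu|_p$, again by \eqref{tail}. For $k<n$ write
\[
\delta_h(A^{a^k}\Delta_ku)=A^{\delta_ha^k}\Delta_ku^h+A^{a^k}\Delta_k\delta_hu .
\]
Since $|\delta_ha^k|\le Cw_n$, the first term is bounded pointwise by $Cw_nV_k^h$. By Bernstein's inequality, the second has norm at most $Cw_k2^{k-n}|V_k|_p$. Summed over $n_0<k<n$, the first terms are controlled by \eqref{head}. The second terms add up to at most
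\[
C\kappa^{-1/2}\frac U{\Lambda_n}\sum_{1\le k<n}2^{k-n}(n/k)^{1/4}\le C\kappa^{-1/2}U/\Lambda_n .
\]
The terms with $k\le n_0$ contribute at most $C'(w_n+2^{-n})|u|_p$, which is at most $C'|u|_p/\Lambda_n$ by \eqref{slow}.
\end{proof}

\subsection{An a priori estimate for the paraproduct}

We use the following known result. It is \cite[Theorem 2.9]{DL}, in the form recorded in \cite[Section 3]{DJK2}. For $p\ge2$ and smooth $m_0$ see also \cite[Section 3.2]{MP}.

\begin{lemma}\label{frozen}
Let $m=m(t,y)$ satisfy Assumption A, and let $1<p<\infty$, $\lambda\ge0$. For each $f\in L_p(E)$, problem \eqref{cp} has a unique solution $u\in\HH^\alpha_p(E)$, and $|\partial^\alpha u|_p+\lambda|u|_p\le C|f|_p$.
\end{lemma}

\begin{lemma}\label{apriori}
Under Assumption A there is $\lambda_1=\lambda_1(d,\alpha,p,K,\eta,w)$ such that, for $\lambda\ge\lambda_1$ and $u\in\HH^\alpha_p(E)$,
\[
|\partial^\alpha u|_p+\lambda|u|_p\le C|\partial_tu-Pu+\lambda u|_p .
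\]
\end{lemma}

\begin{proof}
Take a real $\zeta\in\mathcal S$ with spectrum in the unit ball and $\int|\zeta|^pdx=1$. For $n\ge1$, to be chosen below, let $\zeta_z(x)=2^{nd/p}\zeta(2^n(x-z))$. For a family of functions $g_z$ put $\tn{g_z}=(\int|g_z|_p^p\,dz)^{1/p}$. Then $\tn{\zeta_zg}=|g|_p$. Let $A_z=A^m_{t,z}$ and $F=\partial_tu-Pu+\lambda u$. We have
\begin{equation}\label{loc}
(\partial_t-A_z+\lambda)(\zeta_zu)=\zeta_zF+\zeta_z(P-A_z)u-[A_z,\zeta_z]u,
\end{equation}
where
\[
[A_z,\zeta_z]u=uA_z\zeta_z+\int\delta_yu\,\delta_y\zeta_z\,m(t,z,y)\dy .
\]
Here $\tn{\delta_yu\,\delta_y\zeta_z}\le C_n(|y|^{1+\alpha/2}\wedge1)|u|_{\alpha/2,p}$, and $1+\alpha/2>\alpha$. Together with \eqref{dec}, this gives $\tn{[A_z,\zeta_z]u}\le C_n|u|_{\alpha/2,p}$. The same bound holds for $[\partial^\alpha,\zeta_z]u$.

Next,
\[
\zeta_z(P-A_z)u=\sum_k\zeta_zA^{m_k-m(\cdot,z,\cdot)}\Delta_ku .
\]
The terms with $k\le n+2$ contribute at most $C_n|u|_p$. For $k\ge n+3$ the $k$th term has spectrum in $\{2^{k-3}\le|\xi|\le2^{k+3}\}$, and
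\[
|m_k(t,x,y)-m(t,z,y)|\le Cw_n(1+2^n|x-z|).
\]
By \eqref{LP} and Lemma \ref{para}, these terms contribute at most $Cw_nG_0$.

Apply Lemma \ref{frozen} to \eqref{loc} and integrate in $z$. We obtain
\[
|\partial^\alpha u|_p+\lambda|u|_p\le C|F|_p+Cw_n|u|_{\alpha,p}+C_n|u|_{\alpha/2,p}.
\]
Fix $n$ so that $w_n$ is small, interpolate $|u|_{\alpha/2,p}$ between $|u|_p$ and $|u|_{\alpha,p}$, and take $\lambda_1$ large.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $u\in\HH^{\alpha,\kappa}_p(E)$. By Lemmas \ref{para} and \ref{rem}, $AS_nu\to Pu+Ru$ in $L_p(E)$. For $|h|\le2^{-n}$ and $n>n_0$, Lemma \ref{para} and \eqref{slow} give
\begin{equation}\label{comm}
|\delta_hPu-P\delta_hu|_p=|P^{\delta_hm}u^h|_p\le Cw_n|u|_{\alpha,p}\le C\kappa^{-1/2}\|u\|_\alpha/\Lambda_n .
\end{equation}
Hence $\|Pu\|\le C'\|u\|_\alpha$. With Lemma \ref{rem}, this shows that $A$ is bounded.

Suppose that $u$ solves \eqref{cp} with $\lambda\ge\lambda_1$. Then $\partial_tu-Pu+\lambda u=f+Ru$. Apply Lemma \ref{apriori} to $u$ and to $\delta_hu$, and use \eqref{comm} and Lemma \ref{rem}:
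\[
\|\partial^\alpha u\|+\lambda\|u\|\le C\|f\|+C\kappa^{-1/2}\|u\|_\alpha+C'|u|_p .
\]
The constant $C$ depends neither on $w$ nor on $\kappa$. We define $\kappa_0$ by $C\kappa_0^{-1/2}=1/2$. Then, for $\lambda\ge\lambda_2:=\lambda_1+2C'+1$,
\[
\|\partial^\alpha u\|+\lambda\|u\|\le2C\|f\| .
\]
The equation now bounds $\|\partial_tu\|$. For $\lambda<\lambda_2$ we apply this estimate to $e^{(\lambda-\lambda_2)t}u$. This proves the a priori estimate and uniqueness.

The kernels $\tau m+(1-\tau)K$, $0\le\tau\le1$, satisfy Assumption A with the same data. For $\tau=0$ the problem is solvable in $\HH^{\alpha,\kappa}_p(E)$, by Lemma \ref{frozen} applied to $f$ and to $\delta_hf$. The method of continuity gives solvability for $\tau=1$. \qed

\section{Martingale problem}

We recall two standard facts \cite{JS,SV,EK}.

First, let nonnegative kernels $m^n$ converge uniformly to a kernel $m$ that has a modulus. Then solutions of the $(s,x,A^{m^n})$-martingale problems form a tight sequence. Every limit point solves the $(s,x,A^m)$-problem, and the one-dimensional marginals converge along the corresponding subsequence. Solutions exist when $m\ge\eta$ is Lipschitz in $x$ \cite[Section 6]{MP}. By mollification they exist whenever $m\ge\eta$ has a modulus.

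Second, the martingale problem has at most one solution if the one-dimensional marginals are uniquely determined for all starting times and initial laws.

The marginals form a measurable family of probability measures with
\begin{equation}\label{fp}
\mu_t(v)=\mu_0(v)+\int_0^t\mu_r(Av(r,\cdot))\,dr,\qquad 0\le t\le T,\ v\in C_0^\infty(\R^d).
\end{equation}
By bounded convergence, \eqref{fp} extends to $v\in C_b^2(\R^d)$. Thus Theorem \ref{uniq}(a) is a consequence of the next statement.

\begin{proposition}\label{fpu}
Under the assumptions of Theorem \ref{uniq}, two probability solutions $\mu^+,\mu^-$ of \eqref{fp} with the same initial value coincide.
\end{proposition}

\subsection{Auxiliary results}

The idea is to observe a sample of $\mu^+$ or $\mu^-$ through smaller and smaller noise, and to measure what each scale reveals about the sign.

Let $\tau$ be uniform on $[0,T]$, and let $g=\pm1$ be an independent fair sign. Given $(\tau,g)$, let $X$ have law $\mu^g_\tau$. Let $\xi_0,\xi_1,\dots$ be independent of these variables and of each other, with density $\rho(x)=c\exp(-\sqrt{1+|x|^2})$. Note that $|\nabla\rho|\le\rho$ and $|D^2\rho|\le C\rho$. Put
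\[
Z_n=\sum_{k\ge n}2^{-k}\xi_k,\qquad Y_n=X+Z_n,\qquad \F_n=\sigma(\tau,Y_0,\dots,Y_n).
\]
Let $\gamma_n$ be the density of $Z_n$ and $\rho_n$ that of $2^{-n}\xi_n$. Define
\[
q_n(t)=\gamma_n*\frac{\mu_t^++\mu_t^-}2,\qquad r_n(t)=\gamma_n*\frac{\mu_t^+-\mu_t^-}2,\qquad h_n=\frac{r_n}{q_n},\qquad H_n(t)=\int\frac{r_n^2}{q_n}\,dx .
\]
Since $\gamma_n=\rho_n*\gamma_{n+1}$, the functions $h_n(t,\cdot)$ are bounded in $C^2_b$, uniformly in $t$. The sequence
\[
M_n=h_n(\tau,Y_n)=\E[g\mid\F_n]
\]
is a martingale bounded by $1$. In this section $\|\cdot\|$ is the $L_2$-norm of a random variable. Set
\[
D_n=\|M_{n+1}-M_n\|,\qquad c_n(y)=\E[(g-M_n)\,m(\tau,X,y)\mid\F_n],\qquad \Gamma_n=\sup_y\|c_n(y)\|,
\]
and $D_n^*=\sup_{k\ge n}D_k$, $\Gamma_n^*=\sup_{k\ge n}\Gamma_k$. All these numbers are finite.

\begin{lemma}\label{energy}
There is $C_1=C_1(d,\alpha,\eta)\ge1$ such that, for $n\ge1$,
\[
D_n^*\le C_1\Gamma_n^*,\qquad H_n(T)\le C_1T\,2^{n\alpha}(\Gamma_n^*)^2 .
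\]
\end{lemma}

\begin{proof}
Here $C=C(d,\alpha,\eta)$. We write $h,q,r,Y$ for $h_n,q_n,r_n,Y_n$ and omit the time argument of $h$.

Apply \eqref{fp} to $\gamma_n(x-\cdot)$. It shows that $q$ and $r$ are Lipschitz in $t$, with derivatives bounded in $L_1(\R^d)$. Moreover, for $v\in C^2_b$,
\[
\int v\,\partial_tq\,dx=\E[A_{t,X}v(Y)\mid\tau=t],\qquad \int v\,\partial_tr\,dx=\E[g\,A_{t,X}v(Y)\mid\tau=t].
\]
We have $\partial_t(r^2/q)=2h\,\partial_tr-h^2\partial_tq$ and $\nabla^\alpha_y(h^2)=2h\nabla^\alpha_yh+(\delta_yh)^2$. Since $H_n(0)=0$, it follows that
\[
\frac{H_n(T)}T=2\E\big[(g-M_n)A_{\tau,X}h(Y)\big]-\E\int(\delta_yh(Y))^2\,m(\tau,X,y)\dy .
\]
If $\alpha=1$, we use \eqref{canc} to replace $\chi_1(y)$ by $1_{|y|\le2^{-n}}$ in $\nabla^\alpha_y$. Conditioning on $\F_n$, we get
\begin{equation}\label{en1}
\frac{H_n(T)}T+\eta I\le2\Gamma_n\int\|\nabla^\alpha_yh(Y)\|\dy,\qquad I=\int\|\delta_yh(Y)\|^2\dy<\infty .
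\end{equation}

To bound the derivatives of $h$, let $L_z=\rho_n(Y+z-Y_{n+1})/\rho_n(Y-Y_{n+1})$. Since $q_n=\rho_n*q_{n+1}$ and $r_n=\rho_n*r_{n+1}$,
\[
h(Y+z)-h(Y)=\frac{\E[(M_{n+1}-M_n)L_z\mid\F_n]}{\E[L_z\mid\F_n]} .
\]
For $|z|\le2^{-n}$ we have $e^{-1}\le L_z\le e$ and $|D_z^jL_z|\le C2^{jn}$, $j=1,2$. Therefore $\|D^jh(Y+z)\|\le C2^{jn}D_n$ for these $z$ and $j$.

This bound controls the part $|y|\le2^{-n}$ of the integral on the right of \eqref{en1}. When $\alpha>1$, it also controls the gradient term on $|y|>2^{-n}$. What remains is estimated by the Cauchy--Schwarz inequality. Thus
\[
\int\|\nabla^\alpha_yh(Y)\|\dy\le C2^{n\alpha}D_n+C2^{n\alpha/2}I^{1/2},
\]
and \eqref{en1} becomes
\begin{equation}\label{en2}
\frac{H_n(T)}T+\frac\eta2I\le C2^{n\alpha}(\Gamma_n^2+\Gamma_nD_n).
\end{equation}

On the other hand, $M_{n-1}$ is the best $\F_{n-1}$-measurable approximation to $M_n$. Also $Y_{n-1}=Y+2^{1-n}\xi_{n-1}$, and $\rho_{n-1}(y)\le C2^{-n\alpha}|y|^{-d-\alpha}$. Hence
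\[
D_{n-1}^2\le\|h(Y_{n-1})-h(Y)\|^2=\int\|\delta_yh(Y)\|^2\rho_{n-1}(y)\,dy\le C2^{-n\alpha}I .
\]
With \eqref{en2}, this gives $D_{n-1}^2\le C(\Gamma_n^2+\Gamma_nD_n)$ for all $n\ge1$. Taking suprema, $(D_n^*)^2\le C((\Gamma_n^*)^2+\Gamma_n^*D_n^*)$, which is the first claim. The second then follows from \eqref{en2}.
\end{proof}

Put $v_k=w(2^{-k/2})$ and $\epsilon_k=2\sup w\cdot\mathbf P(|Z_0|>2^{k/2})^{1/2}$. Both sequences are nonincreasing. Since $Z_0$ has an exponential moment, $\epsilon_k\le C\exp(-c2^{k/2})$.

\begin{lemma}\label{chain}
For all integers $0\le n_0<n_1<\dots<n_L$, where $L\ge0$,
\[
\Gamma^*_{n_0}\le\sum_{i<L}\Big(v_{n_i}(n_{i+1}-n_i)^{1/2}D^*_{n_i}+\epsilon_{n_i}\Big)+v_{n_L}+\epsilon_{n_L}.
\]
\end{lemma}

\begin{proof}
Write $g-M_{n_0}=\sum_{i\le L}U_i$, where $U_i=M_{n_{i+1}}-M_{n_i}$ for $i<L$ and $U_L=g-M_{n_L}$. Since $\E[U_i\mid\F_{n_i}]=0$,
\[
c_{n_0}(y)=\sum_{i\le L}\E\big[U_i\,\big(m(\tau,X,y)-m(\tau,Y_{n_i},y)\big)\mid\F_{n_0}\big].
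\]
The variable $Z_k$ has the law of $2^{-k}Z_0$, and $|U_i|\le2$. So the $i$th term has norm at most
\[
\|U_i\,w(|Z_{n_i}|)\|\le v_{n_i}\|U_i\|+\epsilon_{n_i}.
\]
By orthogonality, $\|U_i\|\le(n_{i+1}-n_i)^{1/2}D^*_{n_i}$ for $i<L$, and $\|U_L\|\le1$. This proves the bound for $\Gamma_{n_0}$.

For $k>n_0$, apply it to the chain formed by $k$ and those $n_i$ that exceed $k$. By monotonicity the right-hand side does not increase.
\end{proof}

\subsection{Proof of Theorem \ref{uniq}}

\begin{proof}[Proof of Proposition \ref{fpu}]
Let $b=(2C_1)^{-2}$ and $\ell_0=b/300$. Take any $n_0\ge1$ with $v_{n_0}^2\le b$, and define $n_{i+1}=n_i+\lfloor b/v_{n_i}^2\rfloor$. Then
\begin{equation}\label{step}
b/2\le(n_{i+1}-n_i)v_{n_i}^2\le b .
\end{equation}
Fix $L$, and let $F_i$ be the right-hand side of Lemma \ref{chain} for the chain $n_i<\dots<n_L$. By Lemmas \ref{energy} and \ref{chain}, $D^*_{n_i}\le C_1F_i$. Therefore
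\[
F_i\le\sqrt b\,C_1F_i+\epsilon_{n_i}+F_{i+1},\qquad\text{that is,}\qquad F_i\le2\epsilon_{n_i}+2F_{i+1}.
\]
Since $n_i\ge n_0+i$, iteration gives
\begin{equation}\label{iter}
\Gamma^*_{n_0}\le\sum_{i\ge0}2^{i+1}\epsilon_{n_0+i}+2^Lv_{n_L}.
\end{equation}

We claim that $\liminf_L2^Lv_{n_L}=0$. Let $\Sigma_N=\sum_{j=1}^Nv_j^2$, so that $\Sigma_N\le2W_N+O(1)$. If $v_{n_{i+1}}\ge v_{n_i}/4$, then $\Sigma_{n_{i+1}}-\Sigma_{n_i}\ge b/32$ by \eqref{step}. There are at most $32\Sigma_{n_L}/b$ such indices $i<L$. The number $L'$ of the other indices $i<L$ satisfies $4^{L'}\le1/v_{n_L}$. Hence
\[
2^Lv_{n_L}\le v_{n_L}^{1/2}\exp(32\Sigma_{n_L}/b).
\]
Given $N>n_0$, let $L$ be the first index with $n_L\ge N$. Then $\Sigma_{n_L}\le\Sigma_N+b$ and $v_{n_L}^2\le\Sigma_N/N$. So
\[
2^Lv_{n_L}\le e^{32}(\Sigma_N/N)^{1/4}\exp(32\Sigma_N/b).
\]
By \eqref{linf} this tends to zero along a subsequence, because $64/300<1/4$. The claim is proved.

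Thus \eqref{iter} holds without its last term for every large $n_0$, and $\Gamma_n^*$ decays faster than any exponential. By Lemma \ref{energy}, $H_n(T)\to0$. Since $\int|r_n(T,x)|\,dx\le H_n(T)^{1/2}$, we conclude that $\mu_T^+=\mu_T^-$. The same argument applies on every shorter time interval.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniq}(b)]
Now $A\varphi\in C_b(E)$ for $\varphi\in\mathcal T$. Let $\psi_R(x)=\psi(x/R)$, where $\psi$ is smooth, $0\le\psi\le1$, $\psi=0$ near the origin and $\psi=1$ outside a ball. Then $|A\psi_R|\le CR^{-\alpha}$.

Call $\varphi\in\mathcal T$ a \emph{barrier} for $f$ if $\varphi(0,\cdot)\ge0$ and $\partial_t\varphi-A\varphi\ge f$. Let $u_f$ be the pointwise infimum of all barriers.

A viscosity solution $u$ lies below every barrier $\varphi$. Otherwise, for small $\epsilon>0$, large $M$ and all large $R$, the function $u-\varphi-\epsilon t-M\psi_R$ attains a positive maximum at a point with $t>0$. At that point $\epsilon\le MA\psi_R$, which is false for large $R$. By symmetry,
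\begin{equation}\label{sandwich}
-u_{-f}\le u\le u_f .
\end{equation}
The same argument, applied to the function $-t\sup|f|$ in place of $u$, gives $u_f\ge-t\sup|f|$. Clearly $u_f\le t\sup|f|$.

Fix $(t_0,x_0)$ with $t_0>0$. The functional $f\mapsto u_f(t_0,x_0)$ is sublinear on $C_b(E)$. Let $\ell$ be any linear functional below it. Then $\ell$ is positive, and
\[
\ell(\partial_t\varphi-A\varphi)=\varphi(t_0,x_0)\qquad\text{for }\varphi\in\mathcal T\text{ with }\varphi(0,\cdot)=0 .
\]
The choice $\varphi=t\psi_R$ shows that $\ell(\psi_R)\to0$, so $\ell$ is a finite measure. Functions $\varphi(t)$ show that its time marginal is Lebesgue measure on $[0,t_0]$. Write $\ell=\mu_{t_0-t}(dx)\,dt$.

Products $\varphi(t)v(x)$ show that $\mu$ satisfies \eqref{fp} for almost all times, with $\mu_0=\delta_{x_0}$ and kernel $m(t_0-t,x,y)$. Testing with $\psi_R$ gives tightness, so $\mu$ has a weakly continuous version that satisfies \eqref{fp} for all times. By Proposition \ref{fpu} there is only one such $\ell$. By the Hahn--Banach theorem, $f\mapsto u_f(t_0,x_0)$ is then linear.

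Hence $u_f=-u_{-f}$, and \eqref{sandwich} gives uniqueness. The function $u_f$ is both an infimum of classical supersolutions and a supremum of classical subsolutions. It is therefore continuous, and it is a viscosity solution by the usual envelope argument.
\end{proof}

\section{Sharpness of the assumptions}

\subsection{A family of kernels}

Fix a real radial $\chi\in C_0^\infty(\R^d)$ that equals $1$ for $||\xi|-1|\le1/4$ and $0$ for $||\xi|-1|\ge1/2$. Let $\Pi_j$ be the Fourier multiplier $\chi(8^{-j}\xi)$. Let $\sigma(\xi)=c|\xi|^\alpha$ be the symbol of $-\partial^\alpha$. Define $k\in\mathcal S$ by $\hat k=-\sigma\chi$, and put $\psi(y)=|y|^{d+\alpha}k(y)$. Since $k$ is radial with integral zero, the kernel $\psi(8^jy)$ gives the operator $\Pi_j\partial^\alpha$. The number
\[
Q=36\Big(1+\sup_y\sum_j|\psi(8^jy)|\Big)
\]
is finite. Write
\[
c_j=\cos(8^jx_1),\qquad \bw_j=w(8^{-j}),\qquad \bar W_n=\sum_{j=1}^n\bw_j^2 .
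\]
By monotonicity, $\bar W_n\ge\frac13W_{3n}-O(1)$. Fix $N_0\ge1$ with $\bw_{N_0}\le\varepsilon$. From now on all indices $i,j$ exceed $N_0$.

Let $g_j$ be real trigonometric polynomials in $x_1$ with frequencies in $8^{j+1}\Z$. Assume that for each $j$ there is $n\ge j$ such that
\begin{equation}\label{adm}
\deg(g_jc_j)\le2\cdot8^n,\qquad |g_j|\le18\,\bw_n/Q .
\end{equation}
By Bernstein's inequality and the concavity of $w$,
\[
|(g_jc_j)(x)-(g_jc_j)(x')|\le\frac{36}Q\,w(8^{-n})\min(1,8^n|x-x'|)\le\frac{36}Q\,w(|x-x'|).
\]
Therefore
\begin{equation}\label{mdef}
m(x,y)=1-\sum_jg_j(x_1)c_j(x_1)\psi(8^jy)
\end{equation}
is a kernel with modulus $w$, and $|m-1|\le\varepsilon$. The operator and its formal adjoint are
\[
Av=\partial^\alpha v-\sum_jg_jc_j\Pi_j\partial^\alpha v,\qquad A^*v=\partial^\alpha\Big(v-\sum_j\Pi_j(g_jc_jv)\Big).
\]

Let $\av\cdot$ denote the mean of a periodic function of $x_1$. If $G$ is a trigonometric polynomial and $v$ has spectrum in $\{|\xi|\le8^j/4\}$, the support properties of $\chi$ give
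\begin{equation}\label{rule}
\begin{aligned}
\Pi_j(Gc_jv)&=\av G\,c_jv&&\text{if $G$ has frequencies in }8^{j+1}\Z,\\
\Pi_j(Gv)&=0&&\text{if $G$ has frequencies in }2\cdot8^j\Z .
\end{aligned}
\end{equation}
A relation $\sum k_i8^i=0$ with integers $|k_i|\le2$ is trivial. So, for polynomials $p_i$ of degree at most two,
\begin{equation}\label{ind}
\Big\langle\prod_ip_i(c_i)\Big\rangle=\prod_i\av{p_i(c_i)} .
\end{equation}
Given $\theta_j\in[0,1]$, consider the Riesz products $R_n=\prod_{j\le n}(1+\theta_jc_j)$. They are nonnegative and have mean $1$.

\begin{lemma}\label{riesz}
Suppose that $g_j=0$ for $j>n$, and that
\[
\Big\langle g_j\prod_{j<i\le n}(1+\theta_ic_i)\Big\rangle=\theta_j\qquad\text{for }j\le n .
\]
Let $\zeta=1$, or let $\zeta\in\mathcal S$ have spectrum in the unit ball. Then $A^*(\zeta R_n)=\partial^\alpha\zeta$.
\end{lemma}

\begin{proof}
Let $G=g_j\prod_{j<i\le n}(1+\theta_ic_i)$. The spectrum of $\zeta R_{j-1}$ lies in the ball of radius $1+8^j/7\le8^j/4$. By \eqref{rule},
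\[
\Pi_j(g_jc_j\zeta R_n)=\Pi_j\big(G(c_j+\theta_jc_j^2)\zeta R_{j-1}\big)=\theta_jc_j\zeta R_{j-1}=\zeta(R_j-R_{j-1}).
\]
The sum over $j$ telescopes to $\zeta R_n-\zeta$.
\end{proof}

Below, $\zeta\ne0$ is a real even Schwartz function such that $\hat\zeta\ge0$ is supported in the open unit ball.

\subsection{Proof of Theorem \ref{sharp}(a)}

Take $g_j=\theta_j=\bw_j/Q$, and let $\Theta_n=\sum_{j\le n}\theta_j^2$. Then $\Theta_n\ge W_{3n}/(3Q^2)-O(1)$. With $\beta=1/(8p)$, put
\[
f_n=\zeta\prod_{j\le n}(1+\beta\theta_jc_j).
\]
The functions in $L_p(\R^d)$ with spectrum in $\{|\xi|\le3\cdot8^n\}$ form a space that is invariant under $A$. On this space $A$ is bounded, and its terms with $j>n$ vanish. So $u_n(t)=\int_0^te^{sA}f_n\,ds$ solves \eqref{cp} with $f=f_n$, and Lemma \ref{riesz} gives
\[
t\int f_n\zeta R_n\,dx=\int u_n(t)\,\zeta R_n\,dx-\int_0^t\!\!\int u_n\,\partial^\alpha\zeta\,dx\,ds .
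\]
The function $\zeta(R_j-R_{j-1})$ has spectrum where $|\xi|\asymp8^j$. Its $L_{p'}$-norm is $O(8^{j\alpha/2})$, because $\theta_j\to0$. Hence $\zeta R_n$ is bounded in $H^{-\alpha}_{p'}(\R^d)$. Integrating in $t$ and using \eqref{ind}, we get
\[
C|u_n|_{\alpha,p}\ge\int f_n\zeta R_n\,dx=\int\zeta^2dx\,\prod_{j\le n}\Big(1+\frac{\beta\theta_j^2}2\Big)\ge c\,e^{\beta\Theta_n/4}.
\]

For $p|s|\le1/2$ we have $(1+s)^p\le e^{ps}\le(1+ps)e^{p^2s^2}$. With \eqref{ind}, this gives $|f_n|_p\le Ce^{p\beta^2\Theta_n}=Ce^{\beta\Theta_n/8}$. By Bernstein's inequality, $\omega_k(f_n)\le C\min(1,2^{3n-k})|f_n|_p$. Since $w_k\to0$, it follows that $\|f_n\|_{p,\kappa}\le Ce^{\kappa W_{3n}}|f_n|_p$. Altogether,
\[
\frac{|u_n|_{\alpha,p}}{\|f_n\|_{p,\kappa}}\ge c\exp\Big(W_{3n}\Big(\frac1{192Q^2p}-\kappa\Big)\Big).
\]
This tends to infinity if $\kappa\le\kappa_1/p$, where $\kappa_1=1/(200Q^2)$. \qed

\subsection{Blocks of frequencies}

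Let $\ell_1=15Q^2$. In both (b) and (c) we then have $\limsup\bar W_n/\log n>5Q^2$. Define $N_l$ as the first $N>N_{l-1}$ with
\[
(N-N_{l-1})\,\bw_N^2\ge Q^2 .
\]
It exists, since otherwise $\bar W_n\le Q^2\log n+O(1)$. Put
\[
B_l=\{N_{l-1}+1,\dots,N_l\},\qquad n_l=N_l-N_{l-1},\qquad b_l=\log\bw_{N_l}^{-2}.
\]
By minimality,
\begin{equation}\label{B1}
n_l\bw_{N_l}^2\ge Q^2,\qquad k\,\bw^2_{N_{l-1}+k}\le2Q^2\quad(1\le k\le n_l).
\end{equation}
In particular $n_l\to\infty$. Also
\[
\sum_{j\in B_l}\bw_j^2\le\int_0^{n_l}\min\big(\bw_{N_{l-1}}^2,\,2Q^2/s\big)\,ds\le2Q^2(1+b_l-b_{l-1}),
\]
and therefore
\begin{equation}\label{B2}
\bar W_{N_l}\le2Q^2(l+b_l)+O(1).
\end{equation}

We use the classical complex Riesz products \cite{Zyg}
\[
h_l=\operatorname{Im}\prod_{i\in B_l}\big(1+\ii\,n_l^{-1/2}c_i\big).
\]
They are even, and $|h_l|\le e^{1/2}$. By \eqref{ind}, $\av{h_l}=0$ and $\av{h_lc_i}=\frac12n_l^{-1/2}1_{i\in B_l}$. In both remaining examples,
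\begin{equation}\label{gdef}
g_j=\gamma_l\,n_{l+1}^{-1/2}h_{l+1}\quad\text{for }j\in B_l,\qquad\text{with }0\le\gamma_l\le4e .
\end{equation}
Condition \eqref{adm} holds with $n=N_{l+1}$, by \eqref{B1} and $4e^{3/2}<18$.

\subsection{Proof of Theorem \ref{sharp}(b)}

Take $\gamma_l=2e$. We first check that
\begin{equation}\label{io}
e^{-l}\sqrt{n_l}\le\sqrt2\,Q\qquad\text{for infinitely many }l .
\end{equation}
If not, \eqref{B1} gives $b_l>2l$ for all large $l$. It also gives $b_l\le\log N_l$. By \eqref{B2} and \eqref{B1}, for $N\in B_{l+1}$ we then have
\[
\bar W_N\le3Q^2\log N_l+2Q^2\log N+O(1)\le5Q^2\log N+O(1),
\]
a contradiction.

Let $f=\zeta c_J$ with $J\in B_{l_0}$, where $l_0$ is chosen below. Suppose that $u\in\HH^\alpha_p(E)$ solves \eqref{cp}. If $v\in\mathcal S$ has spectrum in the unit ball, \eqref{rule} and $\av{g_j}=0$ give
\[
\sum_j\Pi_j\big(g_jc_j\,e^{\pm\ii8^ix_1}v\big)=\sum_{j<i}\av{g_jc_i}\,c_jv=\frac e{n_l}\sum_{j\in B_{l-1}}c_jv,\qquad i\in B_l,
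\]
where $B_0=\emptyset$. Let $\mathbf e_1$ be the first coordinate vector. For $|\xi|<1$ put
\[
U_j^\pm(t,\xi)=\hat u(t,\xi\pm8^j\mathbf e_1),\qquad \sigma_j^\pm(\xi)=\sigma(\xi\pm8^j\mathbf e_1).
\]
Testing \eqref{cp} with $e^{\pm\ii8^ix_1}v$, we obtain for $i\in B_l$
\[
\partial_tU_i^\pm=-\sigma_i^\pm U_i^\pm+\frac e{2n_l}\sum_{j\in B_{l-1}}\big(\sigma_j^+U_j^++\sigma_j^-U_j^-\big)+\frac12\hat\zeta\,1_{i=J},\qquad U_i^\pm(0)=0 .
\]
This system is triangular. So the distributions $U_i^\pm$ are smooth nonnegative functions, and they vanish in the blocks before $B_{l_0}$. Put
\[
Y_l=e^{-l}\sum_{j\in B_l,\pm}U_j^\pm,\qquad \Phi_l=e^{-l}\sum_{j\in B_l,\pm}\sigma_j^\pm U_j^\pm,\qquad F=e^{-l_0}\hat\zeta .
\]
Then $\partial_tY_l=-\Phi_l+\Phi_{l-1}+F1_{l=l_0}$. Hence, for $l\ge l_0$,
\[
\sum_{k=l_0}^lY_k(t)+\int_0^t\Phi_l\,ds=tF .
\]
In particular $\int_0^T\Phi_k\,dt\le TF$ for all $k$. Also $Y_k\le C8^{-\alpha k}\Phi_k$. Integrating the last identity in $t$, we find
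\[
\int_0^T(T-t)\Phi_l\,dt\ge\frac{T^2}2F-CT8^{-\alpha l_0}F\ge\frac{T^2}4F,
\]
provided $l_0$ is large. Multiply by $\hat\zeta$ and integrate in $\xi$. With $z_l=e^{-l}\zeta\sum_{j\in B_l}c_j$, this gives
\[
-\int_0^T(T-t)\int\partial^\alpha u\;z_l\,dx\,dt\ge c>0,\qquad l\ge l_0 .
\]
The $L_{p'}$-norm of a lacunary sum over a period is bounded by a multiple of the $\ell_2$-norm of its coefficients \cite[Chapter V]{Zyg}. So $z_l$ is bounded in $L_{p'}(\R^d)$ along the subsequence \eqref{io}. Its spectrum moves to infinity, so it tends weakly to zero there. This contradicts $\partial^\alpha u\in L_p(E)$. \qed

\subsection{Proof of Theorem \ref{sharp}(c)}

\emph{The kernel.} Now $\bar W_N\ge5Q^2\log N$ for all large $N$. For $N'=\lceil\bw_N^{-2}\rceil$ we have $\bar W_{N'}\le\bar W_N+1$. Hence $\bar W_{N_l}\ge5Q^2b_l-1$ for large $l$. With \eqref{B2} this gives $b_l\le2l/3+O(1)$, that is, $\bw_{N_l}\ge ce^{-l/3}$. Therefore the numbers
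\[
\tau_l=\frac1{2Q}\inf_{k\ge0}e^k\,\bw_{N_{l+k}}
\]
are positive. They satisfy $\tau_l\le e\tau_{l+1}$ and, by \eqref{B1}, $\tau_l\sqrt{n_l}\le1$. Put $\theta_j=\tau_l$ for $j\in B_l$.

For $0\le s\le1$ we have $\operatorname{Im}(1+\ii s/n)^n\ge\sin(n\arctan(s/n))\ge s/2$. So \eqref{ind} gives
\[
\varrho_l:=\Big\langle h_l\prod_{i\in B_l}(1+\theta_ic_i)\Big\rangle=\operatorname{Im}\Big(1+\frac{\ii\,\tau_l}{2\sqrt{n_l}}\Big)^{n_l}\ge\frac{\tau_l\sqrt{n_l}}4 .
\]
In \eqref{gdef} we choose $\gamma_l=\tau_l\sqrt{n_{l+1}}/\varrho_{l+1}$, which is at most $4e$. This defines $m$. By \eqref{ind}, for $j\in B_l$ and $n\ge N_{l+1}$,
\begin{equation}\label{two}
\av{g_j}=0,\qquad \Big\langle g_j\prod_{j<i\le n}(1+\theta_ic_i)\Big\rangle=\theta_j .
\end{equation}

\emph{Two approximations.} Let $m^{L,0}$ be the kernel \eqref{mdef} with $g_j$ replaced by $0$ for $j>N_L$. Let $m^{L,1}$ be the same kernel, except that $g_j=\tau_{L+1}$ for $j\in B_{L+1}$. Both satisfy \eqref{adm}, and both converge uniformly to $m$ as $L\to\infty$. Denote the operators by $A^{L,0}$ and $A^{L,1}$. By \eqref{two} and Lemma \ref{riesz}, used first with all $\theta_j=0$ and then with the $\theta_j$ above,
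\begin{equation}\label{inv}
(A^{L,0})^*1=0,\qquad (A^{L,1})^*R_{N_{L+1}}=0 .
\end{equation}

Fix $l\le L$ and $J=N_l$. For $j<J$, the operator $\Pi_j$ annihilates all frequencies in $8^J\Z$. So $A^{L,\nu}$, $\nu=0,1$, preserves the finite-dimensional space of trigonometric polynomials in $x_1$ with frequencies in $8^J\Z$ and degree at most $4\cdot8^{N_{L+1}}$. Let $U^{L,\nu}(t)=\exp(tA^{L,\nu})c_J$. By \eqref{inv}, for all $t$,
\[
\av{U^{L,0}(t)}=0,\qquad \av{U^{L,1}(t)R_{N_{L+1}}}=\av{c_JR_{N_{L+1}}}=\tau_l/2 .
\]
Let $U$ be one of these two functions. At a maximum point of $U(t,\cdot)$, use $m^{L,\nu}\ge1/2$ and keep only the jumps with $|y_1|\le\pi8^{-J}$. This gives
\[
A^{L,\nu}U\le c\,8^{\alpha J}(\av U-\max U),\qquad c=c(d,\alpha)>0 .
\]
The analogous inequality holds at a minimum point. Thus $|U|\le1$, and the oscillation of $U(t,\cdot)$ is at most $2\exp(-c8^{\alpha J}t)$. It follows that
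\begin{equation}\label{gap}
U^{L,1}(t,x)-U^{L,0}(t,x)\ge\frac{\tau_l}2-4\exp(-c\,8^{\alpha N_l}t),
\end{equation}
uniformly in $L\ge l$ and $x$. Moreover, $\tau_l\ge\tau_1e^{1-l}$ and $N_l/l\to\infty$. Therefore
\begin{equation}\label{big}
8^{\alpha N_l}\tau_l\to\infty .
\end{equation}

\emph{The martingale problem.} Let $\mathbf P^{L,\nu}$ solve the $(s,x,A^{L,\nu})$-martingale problem. Under this law, $c_J(X_t)$ has expectation $U^{L,\nu}(t-s,x)$. Along a subsequence $\mathbf P^{L,\nu}\to\mathbf P^\nu$, $\nu=0,1$, and both limits solve the $(s,x,A)$-problem. Given $t>s$, by \eqref{big} we can choose $l$ so large that the right side of \eqref{gap} is positive at time $t-s$. Then $c_J(X_t)$ has different expectations under $\mathbf P^0$ and $\mathbf P^1$.

\emph{The Cauchy problem.} The function $u^{L,\nu}=\int_0^tU^{L,\nu}ds$ is a classical solution of \eqref{cp} for the operator $A^{L,\nu}$, with $f=c_J$. It satisfies $|u^{L,\nu}|\le T$, $|\partial_tu^{L,\nu}|\le1$ and $|A^{L,\nu}u^{L,\nu}|\le2$.

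We use the H\"older estimate of \cite[Theorem 12.1]{CS}. If a kernel $a$ is even in $y$ and lies between $1/2$ and $3/2$, then some H\"older norm of $v\in C_b^2$ is at most $C(\sup|v|+\sup|A^av|)$, with exponent and constant depending only on $d$ and $\alpha$. So the periodic functions $u^{L,\nu}$ are equicontinuous. Along a subsequence they converge uniformly to functions $u^0$ and $u^1$.

Since $A^{L,\nu}\varphi\to A\varphi$ uniformly for $\varphi\in\mathcal T$, both limits are viscosity solutions of \eqref{cp}. By \eqref{gap},
\[
u^1(T,x)-u^0(T,x)\ge T\tau_l/2-C8^{-\alpha N_l},
\]
and by \eqref{big} this is positive when $l$ is large. \qed

\begin{thebibliography}{99}

\bibitem{BT} Bass, R.F. and Tang, H., The martingale problem for a class of stable-like processes, \emph{Stochastic Process. Appl.} 119 (2009) 1144--1167.

\bibitem{BHS} Berger, N., Hoffman, C. and Sidoravicius, V., Nonuniqueness for specifications in $\ell^{2+\epsilon}$, arXiv:math/0312344.

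\bibitem{BKRS} Bogachev, V.I., Krylov, N.V., R\"ockner, M. and Shaposhnikov, S.V., \emph{Fokker--Planck--Kolmogorov Equations}, AMS, 2015.

\bibitem{BK} Bramson, M. and Kalikow, S., Nonuniqueness in $g$-functions, \emph{Israel J. Math.} 84 (1993) 153--160.

\bibitem{CS} Caffarelli, L. and Silvestre, L., Regularity theory for fully nonlinear integro-differential equations, \emph{Comm. Pure Appl. Math.} 62 (2009) 597--638.

\bibitem{DJK1} Dong, H., Jung, P. and Kim, D., Boundedness of non-local operators with spatially dependent coefficients and $L_p$-estimates for non-local equations, \emph{Calc. Var. Partial Differential Equations} 62 (2023); arXiv:2111.04029.

\bibitem{DJK2} Dong, H., Jung, P. and Kim, D., Boundedness and $L_p$-estimates for non-local operators with square-Dini continuous coefficients, arXiv:2611.31039, 2026.

\bibitem{DK} Dong, H. and Kim, D., On $L_p$-estimates for a class of non-local elliptic equations, \emph{J. Funct. Anal.} 262 (2012) 1166--1199.

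\bibitem{DL} Dong, H. and Liu, Y., Sobolev estimates for fractional parabolic equations with space-time non-local operators, \emph{Calc. Var. Partial Differential Equations} 62 (2023); arXiv:2108.11840.

\bibitem{EK} Ethier, S.N. and Kurtz, T.G., \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.

\bibitem{Fig} Figalli, A., Existence and uniqueness of martingale solutions for SDEs with rough or degenerate coefficients, \emph{J. Funct. Anal.} 254 (2008) 109--153.

\bibitem{FV} Fleming, W.H. and Vermes, D., Convex duality approach to the optimal control of diffusions, \emph{SIAM J. Control Optim.} 27 (1989) 1136--1155.

\bibitem{JS} Jacod, J. and Shiryaev, A.N., \emph{Limit Theorems for Stochastic Processes}, Springer, 1987.

\bibitem{JX} Jiang, Y. and Xu, L., A counterexample to integral Aleksandrov--Bakelman--Pucci estimates for a nonlocal operator, arXiv:2610.16162, 2026.

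\bibitem{Jin} Jin, P., Uniqueness in law for stable-like processes of variable order, arXiv:1802.01151.

\bibitem{JO} Johansson, A. and \"Oberg, A., Square summability of variations of $g$-functions and uniqueness of $g$-measures, \emph{Math. Res. Lett.} 10 (2003) 587--601.

\bibitem{JOP} Johansson, A., \"Oberg, A. and Pollicott, M., Unique Bernoulli $g$-measures, \emph{J. Eur. Math. Soc.} 14 (2012) 1599--1615.

\bibitem{Kry} Krylov, N.V., \emph{Lectures on Elliptic and Parabolic Equations in Sobolev Spaces}, AMS, 2008.

\bibitem{MP} Mikulevicius, R. and Pragarauskas, H., On the Cauchy problem for integro-differential operators in Sobolev classes and the martingale problem, \emph{J. Differential Equations} 256 (2014) 1581--1626. Section numbers refer to the arXiv version of December 2011.

\bibitem{Nad} Nadirashvili, N., Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 24 (1997) 537--549.

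\bibitem{Ryu} Ryu, J., Sobolev regularity for nondivergence form nonlocal equations with irregular kernels, arXiv:2611.20875, 2026.

\bibitem{St} Stein, E.M., \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{SV} Stroock, D.W. and Varadhan, S.R.S., \emph{Multidimensional Diffusion Processes}, Springer, 1979.

\bibitem{Zyg} Zygmund, A., \emph{Trigonometric Series}, Vol.~I, Cambridge University Press, 1959.

\end{thebibliography}

\end{document}
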